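\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Dimension of Global Variations of Hodge Structure]{Contact Systems and the Maximal Dimension of Global Variations of Hodge Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 14D07; Secondary 14C30, 32G20}

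\begin{abstract}
We prove that a variation of Hodge structure of weight \(w\geq 2\) on a quasi-projective variety, with Zariski dense monodromy, has period image of dimension at most \(m=\min_{0<p<w}h^{p,w-p}\). This bound is attained by variations of geometric origin whenever \(m\leq 2h^{w,0}\), and in weight two whenever \(h^{1,1}\leq 10h^{2,0}+8\). For an arbitrary simple monodromy group of non-Hermitian type, the dimension is at most that of a Legendre submanifold in the smallest contact system contained in Griffiths' horizontal system. It follows that in every period domain the maximal dimension of a global variation is that of a Hermitian symmetric subdomain. This can be strictly less than the maximal dimension of a germ.
\end{abstract}

\maketitle

\section{Introduction}

Locally, a variation of Hodge structure is an integral manifold of Griffiths' horizontal system on a period domain \(D\). The largest dimension of such a germ is a quadratic function of the Hodge numbers, by the work of Carlson \cite{C}, Carlson, Kasparian and Toledo \cite{C-K-T} and Mayer \cite{M}. Robles \cite{R} treated general Mumford--Tate domains. Mayer's method is to write the horizontal system as a collection of coupled contact systems, and he uses it to show that the maximal germs are rigid in most cases.

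The variations that come from algebraic geometry are more than germs. They are defined on quasi-projective varieties, and we call such variations {\it global}. By the dimension of a variation we mean the generic rank of its period map. The local theory leaves two questions open:
\begin{itemize}
\item How large can a global variation be, especially if its monodromy is Zariski dense?
\item Is the bound attained by variations of geometric origin?
\end{itemize}
Mayer raises the second question for the maximal germs at the end of \cite{M}, following the weight two result of Carlson and Simpson \cite{C-S}. Khelifa \cite[Question 1.1]{Kh} asks for a sharp global bound in the Hodge generic case.

Write \(h^p=h^{p,w-p}\). Variations with classifying space \(D\) are real and polarized by a form \(Q\). We do not assume that they have an invariant lattice. Their monodromy is {\it Zariski dense} if its closure contains the identity component of \(\operatorname{Aut}(Q)\). Our main result is the following.

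\begin{thm}\label{mainthm}
Let \(D\) be a period domain of weight \(w\geq 2\) with \(h^0,\ldots,h^w>0\), and let
\[m=\min\{h^1,\ldots,h^{w-1}\}.\]
\begin{enumerate}
\item A global variation with classifying space \(D\) and Zariski dense monodromy has dimension at most \(m\).
\item There is such a variation which is of geometric origin and has dimension exactly \(m\), provided that
\begin{enumerate}
\item \(m\leq 2h^{w,0}\), or
\item \(w=2\) and \(h^{1,1}\leq 10h^{2,0}+8\).
\end{enumerate}
It can be chosen to be defined over \(\Z\) if \(h^1=\cdots=h^{w-1}\), in particular in weights two and three.
\end{enumerate}
\end{thm}

The number \(m\) has a simple meaning in the coordinates of \cite{M}. There the horizontal system is generated by the entries of matrices \(dY_{j+2,j}-Y_{j+2,j+1}dY_{j+1,j}\). A single entry is a classical contact form in \(2h^{j+1}+1\) variables, and its integral manifolds have dimension at most \(h^{j+1}\). A germ can be much larger, because it can move in the variables which this entry does not involve. A global variation with Zariski dense monodromy obeys the bound for each single entry.

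The closest earlier result is due to Khelifa \cite{Kh}. For Hodge generic integral variations of level at least three, he bounds the dimension by the codimension of a Mumford--Tate subdomain, minus one. For period domains he obtains \(\sum_{p>k}h^p-1\) in weight \(w=2k\geq4\), and \(\sum_ph^p-\max_ph^p-2\) in odd weight. He observes that sextic fourfolds attain his bound. If all Hodge numbers equal \(h\), his bounds are \(kh-1\) and \(wh-2\), and Theorem~\ref{mainthm} shows that the true maximum is \(h\). Weight two is not covered by \cite{Kh}. In that weight, Carlson and Toledo \cite{C-T} found a Hodge generic family of surfaces which attains the local bound.

The upper bound holds in an intrinsic form for every monodromy group. A simple factor \(\g\) of the monodromy Lie algebra is graded by its Hodge decomposition. We call it {\it Hermitian} if \(\g^{-2,2}=0\). Otherwise, its {\it contact rank} \(r(\g)\) is half the smallest rank of a form \(\varphi([\,\cdot\,,\cdot\,])\) on \(\g^{-1,1}\), where \(0\neq\varphi\in(\g^{-2,2})^*\). Let \(d(V)\) denote the dimension of a variation \(V\), let \(d(\g)\) be the dimension of the adjoint variation on \(\g\), and let \(\theta\) be the derivative of the period map.

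\begin{thm}\label{generalthm}
Let \(V\) be a global complex variation on \(X\), and let \(\g\) be a non-Hermitian simple factor of its monodromy Lie algebra.
\begin{enumerate}
\item We have \(d(\g)\leq r(\g)\leq h^\vee-2\), where \(h^\vee\) is the dual Coxeter number of \(\g\).
\item If \(V\) is defined over \(\Q\) and its connected adjoint monodromy group is \(\Q\)-simple, then \(d(V)=d(\g)\).
\item Suppose that \(\g\) acts irreducibly on \(V\), and let \(p\) satisfy \(F^{p+1}\neq0\) and \(F^p\neq V\). For general \(x\in X\) and general \(v\in\Gr_F^{p+1}V_x\), the map
\[\theta(T_xX)\longrightarrow \Gr_F^pV_x,\qquad A\longmapsto Av\]
is injective. In particular \(d(V)\leq\rk \Gr_F^pV\).
\end{enumerate}
\end{thm}

Thus only Hermitian factors can make a global variation large. This answers the first question when no condition is put on the monodromy.

\begin{thm}\label{hermthm}
Let \(D\) be any period domain.
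\begin{enumerate}
\item The maximal dimension of a global variation with classifying space \(D\) equals the maximal dimension of a horizontal Hermitian symmetric subdomain of \(D\).
\item If \(w=2\), \(h^{2,0}\geq3\), and \(h^{1,1}\geq3\) is odd, this dimension is \(\frac12h^{2,0}(h^{1,1}-1)\). It is one less than the maximum for germs, so no maximal dimensional germ is of geometric origin.
\end{enumerate}
\end{thm}

The global input is Proposition~\ref{dichotomy}, a statement of Ax--Schanuel type (cf. \cite{B-T}, \cite{B-C-F-N}) for which we give a short direct proof. The idea of deducing the rank of a map from functional transcendence appears in \cite{A-C-Z}. The idea that horizontality forces intersections to be atypical appears in \cite{K-O} and \cite{B-K-U}, and it underlies \cite{Kh}. We apply these ideas to Schubert conditions adapted to a single contact form, rather than to Mumford--Tate subdomains.

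Section 2 contains the facts about root systems that we need, and Section 3 recalls the structure of global variations. The upper bounds are proved in Section 4. In Section 5 we prove Theorem~\ref{hermthm}, and in Section 6 we construct the variations which attain the bound of Theorem~\ref{mainthm}.

\section{The Contact Rank}

\subsection{Graded Lie Algebras}

Let \(\g=\bigoplus_k\g^k\) be a graded complex simple Lie algebra which is generated by \(\g^{-1}\oplus\g^0\oplus\g^1\). In the applications \(\g^k=\g^{k,-k}\). Put \(F^k\g=\bigoplus_{j\geq k}\g^j\). Choose a Cartan subalgebra \(\mathfrak t\subset\g^0\), and let \(\Phi_k\subset\Phi\) be the set of roots of degree \(k\). There is a base of \(\Phi\) whose elements have degree \(0\) or \(1\). Throughout this section we assume that \(\g\) is not Hermitian, that is, \(\Phi_2\neq\emptyset\).

For \(\varphi\in(\g^{-2})^*\) define a two-form on \(\g^{-1}\) by \(\omega_\varphi(\xi,\eta)=\varphi([\xi,\eta])\). Up to sign, it is the exterior derivative of a one-form of the horizontal system.

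\begin{defi}
The contact rank of \(\g\) is \(r(\g)=\frac12\min_{\varphi\neq0}\rk\omega_\varphi\). For \(\beta\in\Phi_2\), a {\it \(\beta\)-pair} is an unordered pair \(\{\alpha,\alpha'\}\subset\Phi_1\) with \(\alpha+\alpha'=\beta\). We write \(r_\beta\) for the number of \(\beta\)-pairs.
\end{defi}

If \(\varphi\) is the coordinate along \(\g_{-\beta}\), then \(\omega_\varphi\) has rank \(2r_\beta\). The lines \(\C\varphi\) for which the rank is minimal form a projective variety stable under the maximal torus, and this variety has a fixed point. Hence
\begin{equation}\label{rformula}
r(\g)=\min_{\beta\in\Phi_2}r_\beta .
\end{equation}

\begin{ex}\label{contactex}
If \(\beta\) is a long root, there are \(2h^\vee-4\) roots \(\alpha\) with \(\langle\alpha,\beta^\vee\rangle=1\). The grading defined by \(\beta^\vee\), whose horizontal system is a contact structure, therefore has \(r(\g)=h^\vee-2\). For \(G_2,F_4,E_6,E_7,E_8\) this gives \(2,7,10,16,28\).
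\end{ex}

The next proposition provides the Schubert condition used in Section 4.

\begin{prop}\label{borel}
For every \(\beta\in\Phi_2\) there is a Borel subalgebra \(\bb\subset\g\) such that
\[F^{-1}\g+\bb\neq\g\qquad\text{and}\qquad\dim\frac{F^{-1}\g+\bb}{F^0\g+\bb}=r_\beta .\]
\end{prop}

\begin{proof}
Consider the linear form \(\ell_0(\alpha)=\langle\alpha,\beta^\vee\rangle-\deg\alpha\) on the real span of the roots. It vanishes at \(\beta\). If \(\alpha\in\Phi_1\) and \(\ell_0(\alpha)\geq0\), then \(\langle\alpha,\beta^\vee\rangle>0\), so \(\beta-\alpha\) is a root and \(\alpha\) belongs to a \(\beta\)-pair. Thus \(\ell_0\) is negative on the other roots of degree one.

Perturb \(\ell_0\), keeping it zero at \(\beta\), so that it vanishes at no root other than \(\pm\beta\). It is then positive on exactly one member of each \(\beta\)-pair. A second, smaller perturbation gives a form \(\ell\) which vanishes at no root, is positive at \(\beta\), and is positive on exactly \(r_\beta\) roots of degree one.

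Let \(\bb=\mathfrak t\oplus\bigoplus_{\ell(\alpha)>0}\g_\alpha\). The quotient \(\g/(F^0\g+\bb)\) is the sum of the \(\g_{-\alpha}\) with \(\deg\alpha>0\) and \(\ell(\alpha)>0\). Among these roots \(\alpha\) are \(\beta\) and exactly \(r_\beta\) roots of degree one.
\end{proof}

There is a counterpart for representations.

\begin{prop}\label{jump}
Let \(V=\bigoplus V^j\) be a finite dimensional irreducible graded \(\g\)-module. If \(V^{>p}\neq0\) and \(V^{<p}\neq0\), then \(\g\cdot V^{>p}\not\subset V^{\geq p}\).
\end{prop}

\begin{proof}
Suppose that \(\g V^{>p}\subset V^{\geq p}\). The space \(\mathfrak n=\g^{\leq-2}\) is a nonzero ideal of \(\g^{\leq0}\), and \(\mathfrak nV^{p+1}=0\). Since \(\g^{-1}\) generates \(\g^{<0}\) and \(V\) is irreducible, we have \(V^{j-1}=\g^{-1}V^j\) for \(j\leq p+1\). By descending induction, \(\mathfrak nV^j=0\) for all \(j\leq p+1\). Therefore \(\mathfrak nV=\mathfrak nV^{>p}\subset V^{\geq p}\).

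On the other hand \(\mathfrak nV\) is nonzero and stable under \(\g^{\leq0}\), so it contains the lowest weight vector. This vector has degree less than \(p\), a contradiction.
\end{proof}

\subsection{Hermitian Subsystems}

\begin{prop}\label{subsystem}
We have \(r(\g)\leq h^\vee-2\). Moreover, there is a closed symmetric subsystem \(\Psi\subset\Phi_{-1}\cup\Phi_0\cup\Phi_1\) with at least \(r(\g)\) roots of degree one.
\end{prop}

\begin{proof}
In the simply laced case we regard all roots as long.

a) Suppose that \(\Phi_2\) contains a long root \(\beta\). Then \(|\langle\alpha,\beta^\vee\rangle|\leq1\) for \(\alpha\neq\pm\beta\), so both members of a \(\beta\)-pair satisfy \(\langle\alpha,\beta^\vee\rangle=1\). This gives \(r_\beta\leq h^\vee-2\). Since \(\beta\) belongs to some base of \(\Phi\), there is a homomorphism \(\epsilon:\Z\Phi\to\Z/2\) with \(\epsilon(\beta)=1\). Put
\[\Psi=\{\alpha\in\Phi\,|\,\deg\alpha=\langle\alpha,\beta^\vee\rangle,\ \epsilon(\alpha)=0\}.\]
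This subsystem is closed and symmetric. It does not contain \(\pm\beta\), so its degrees are \(0,\pm1\). It contains exactly one member of each \(\beta\)-pair.

b) Suppose that at least two simple roots have degree one. Choose two of them at minimal distance \(k\) in the Dynkin diagram, and let \(\beta\) be the sum of the simple roots along the path joining them. The \(\beta\)-pairs are obtained by cutting one edge of the path, so \(r_\beta=k\leq\rk\g-1\leq h^\vee-2\).

Delete one end of the path, and let \(\Psi\) be generated by the remaining nodes. Unless the path is the whole diagram \(F_4\), we can choose the end so that \(\Psi\) has type \(A_k\). It then has \(k\) roots of degree one and none of higher degree. For \(F_4\), delete the short end. Then \(\Psi\) has type \(B_3\), with five roots of degree one and none of higher degree.

c) Suppose that exactly one simple root \(\delta\) has degree one. We can descend from the highest root to a long simple root by simple reflections which lower the height. The degree changes only under the reflection in \(\delta\). If \(\delta\) is long, it drops by one each time. If \(\delta\) is short and \(\g\neq G_2\), it drops by two each time and ends at zero. In both cases we pass through a long root of degree two, and a) applies. Finally, for \(G_2\) with \(\delta\) short we have \(r(\g)=1\), and we take \(\Psi=\{\pm\delta\}\).
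\end{proof}

\section{Global Variations of Hodge Structure}

\subsection{Definitions}

A complex variation of Hodge structure is a flat bundle \((V,\nabla)\) with a smooth decomposition \(V=\bigoplus H^p\) such that
\[\nabla=\nabla^h+\theta+\theta^*.\]
Here \(\nabla^h\) is a connection which preserves each \(H^p\), \(\theta\) is a \((1,0)\)-form with values in \(\bigoplus\Hom(H^p,H^{p-1})\), and \(\theta^*\) is a \((0,1)\)-form with values in \(\bigoplus\Hom(H^p,H^{p+1})\). We always assume that there is a flat Hermitian form for which the decomposition is orthogonal and which is \((-1)^p\)-definite on \(H^p\). The bundles \(F^p=\bigoplus_{j\geq p}H^j\) are holomorphic.

\begin{defi}
A variation is {\it global} if its base \(X\) is a smooth connected quasi-projective variety. Its {\it dimension} \(d(V)\) is the generic rank of \(\theta:TX\to\End V\). It is {\it of geometric origin} if, on a dense Zariski open set, its complex local system is a direct summand of the cohomology of a smooth projective family.
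\end{defi}

We use two standard facts about global variations. They go back to Griffiths, Deligne and Schmid \cite{S}. For complex coefficients see \cite[\S1]{D2} and \cite{De}.

\begin{itemize}
\item[(A)] The bundle \(V\) has an algebraic structure for which \(\nabla\) is algebraic with regular singularities \cite{D1}. All flat tensors and all the \(F^p\) are algebraic.
\item[(B)] The monodromy representation is semisimple, and the Hodge components of a global flat section are flat. In particular \(\theta\) and \(\theta^*\) annihilate global flat sections, and \(\theta=0\) if the monodromy is finite.
\end{itemize}

\subsection{The Monodromy Lie Algebra}

Let \(\m\subset\End V\) be the flat bundle of Lie algebras of the Zariski closure of the monodromy group. Passing to a finite \'etale cover of \(X\) changes neither \(\m\) nor \(d(V)\). In Sections 3--5 we may therefore assume that this closure is connected. By (B) it is reductive. Let \(\g_1,\ldots,\g_s\) be the simple ideals of \(\m\).

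The following is well known for integral variations (cf. \cite{R}, \cite{B-K-U}).

\begin{prop}\label{structure}
Each \(\g_i\) is a subvariation of \(\End V\), and it is generated by \(\g_i^{-1}\oplus\g_i^0\oplus\g_i^1\). We have \(\theta=\sum\theta_i\), where \(\theta_i\) takes values in \(\g_i^{-1}\), and \(\theta^*\) takes values in \(\bigoplus\g_i^1\). In particular \(d(V)\leq\sum d(\g_i)\).
\end{prop}

\begin{proof}
A reductive group is determined by its invariant tensors, so \(\m\) is the annihilator of the global flat tensors. By (B) these form graded subspaces of the tensor spaces. Hence the one-parameter group which defines the grading of \(V_x\) normalizes the closure of the monodromy group. Being connected, it preserves each simple factor and acts trivially on the central torus. By (B) again, \(\theta\) and \(\theta^*\) take values in \(\m\), and therefore in \(\bigoplus\g_i^{-1}\) and \(\bigoplus\g_i^{1}\) respectively.

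The subalgebra generated by \(\g_i^{-1}\oplus\g_i^0\oplus\g_i^1\) is preserved by \(\nabla^h\), \(\theta\) and \(\theta^*\). It is thus a nonzero flat subbundle of \(\g_i\), so it equals \(\g_i\).
\end{proof}

In a flat frame, parallel transport for \(\nabla^h\) acts on \(\g_i\) by inner automorphisms. In particular the graded algebras \(\g_{i,x}\) are all isomorphic, and \(r(\g_i)\) is well defined when \(\g_i\) is not Hermitian.

\section{Dimension Bounds for Global Variations}

\subsection{Fibers of Developing Maps}

Let \(G\) be a simple adjoint complex group with Lie algebra \(\g\), and let \(Y\) be a smooth connected quasi-projective variety. Let \(P\to Y\) be an algebraic principal \(G\)-bundle with an algebraic flat connection whose monodromy is Zariski dense. Suppose we are given a smooth \(G\)-variety \(Z\) and an equivariant morphism \(\sigma:P\to Z\), that is, an algebraic section of the associated flat bundle with fiber \(Z\).

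Restricting \(\sigma\) to a leaf gives an equivariant holomorphic map \(f:\widetilde Y\to Z\) on the universal cover, the {\it developing map}. The kernel of \(df\) descends to \(Y\). Let \(Y^\circ\) be the Zariski open set where \(df\) has its maximal rank \(e\), and let \(\widetilde Y^\circ\) and \(P^\circ\) be its inverse images.

\begin{prop}\label{dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(a)] For all \(y\in\widetilde Y^\circ\), the image of \(df_y\) contains \(\g\cdot f(y)\).
\item[(b)] For every \(y\in Y^\circ\) there is a morphism \(\iota:(L,l)\to(Y,y)\) from a pointed smooth connected quasi-projective variety such that \(d\iota(T_lL)=\ker df_y\) and \(\iota^*P\) has trivial monodromy.
\end{enumerate}
\end{prop}

\begin{proof}
Let \(\mathfrak h\) be the space of \(A\in\g\) such that \(A\cdot f(y)\in\operatorname{im}df_y\) for all \(y\in\widetilde Y^\circ\). As \(\widetilde Y^\circ\) is connected, it suffices to check this condition on a nonempty open subset. The space \(\mathfrak h\) is invariant under monodromy, so it is \(\g\) or \(0\). In the first case (a) holds. Assume that \(\mathfrak h=0\).

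Let \(Z_0=Z\), and let \(Z_{k+1}\) be the Grassmann bundle of \(e\)-planes in \(TZ_k\). Put \(\sigma_0=\sigma\). Define \(\sigma_{k+1}:P^\circ\to Z_{k+1}\) by sending a point to the image of its horizontal space under \(d\sigma_k\). Locally on a leaf, each \(\sigma_k\) has the same fibers as \(\sigma\) and has rank \(e\), so the definition makes sense. The \(\sigma_k\) are morphisms because the connection is algebraic. The point \(\sigma_k(u)\) records the \(k\)-jet of the submanifold of \(Z\) onto which \(\sigma\) maps the germ of the leaf through \(u\).

Fix \(y\in Y^\circ\). Trivialize \(P\) over a small neighborhood \(U\) of \(y\), so that \(\sigma(y',g)=g^{-1}f(y')\) and \(f\) is a submersion of \(U\) onto a submanifold \(M\subset Z\). Put \(z=f(y)\) and
\[R=\{u\in P^\circ\,|\,\sigma_k(u)=\sigma_k(y,1)\text{ for all }k\}.\]
This is a Zariski closed subset of \(P^\circ\). A point \((y',g)\in U\times G\) lies in \(R\) exactly when \(g\) maps the germ \((M,z)\) onto the germ \((M,f(y'))\).

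Let \((y_s,g_s)\) be a holomorphic arc in \(R\cap(U\times G)\), and fix \(s_0\). Let \(\psi\) be a holomorphic function near \(f(y_{s_0})\) which vanishes on \(M\). The function \(\psi(g_sz')\) is defined for \(s\) near \(s_0\) and for \(z'\) in a connected neighborhood \(M'\) of \(z\) in \(M\). For each \(s\) it vanishes near \(z'=z\), so it vanishes identically. Differentiating at \(s_0\), we see that \(\dot g_{s_0}g_{s_0}^{-1}\) is tangent to \(M\) along the open set \(g_{s_0}M'\). It therefore lies in \(\mathfrak h=0\).

Thus \(g\) is locally constant on \(R\cap(U\times G)\). Near \((y,1)\) the set \(R\) is then the manifold \(f^{-1}(z)\times\{1\}\). Let \(L\) be the smooth locus of the irreducible component of \(R\) through \(l=(y,1)\), and let \(\iota\) be its projection to \(Y\). The variety \(L\) is horizontal near \(l\), hence everywhere. The inclusion \(L\subset P\) is therefore a flat section of \(\iota^*P\), which proves (b).
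\end{proof}

\subsection{Proof of the Bounds}

\begin{proof}[Proof of Theorem~\ref{generalthm}]
Let \(G\) be the adjoint group of \(\g\), and let \(P\to X\) be the flat principal \(G\)-bundle of the local system \(\g\). It is a component of the bundle of Lie algebra isomorphisms \(\g_{x_0}\to\g_x\), so it is algebraic by (A). Write \(\theta_\g\) for the component of \(\theta\) in \(\g\).

We apply Proposition~\ref{dichotomy} to the pullback of \(P\) under various fiber bundles \(\pi:Y\to X\) with connected fibers. These pullbacks still have Zariski dense monodromy. If (a) fails, then (b) and (B) give
\begin{equation}\label{kernel}
\ker df_y\subset\ker(\theta_\g\circ d\pi)\qquad\text{for }y\in Y^\circ.
\end{equation}

1) Choose \(\beta\) with \(r_\beta=r(\g)\), and let \(Z\) be the variety of Borel subalgebras of \(\g\). Let \(Y\) be the variety of pairs \((x,\bb)\), where \(\bb\subset\g_x\) is a Borel subalgebra in the relative position to \(F^0\g_x\) given by Proposition~\ref{borel}. Each fiber of \(Y\to X\) is one orbit of the parabolic group with Lie algebra \(F^0\g_x\). We use the tautological section, so that \(f(x,\bb)=\bb\) in a flat frame.

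At \((x,\bb)\), the map \(df\) sends the vertical tangent space isomorphically onto \((F^0\g+\bb)/\bb\subset\g/\bb\). Parallel transport for \(\nabla^h\) preserves \(Y\), and \(\theta^*\) acts through \(F^0\g\). Hence every lift \(\tilde\xi\) of \(\xi\in T_xX\) satisfies
\[df(\tilde\xi)\equiv\theta_\g(\xi)\pmod{F^0\g+\bb}.\]
The image of \(df\) therefore lies in \((F^{-1}\g+\bb)/\bb\neq\g/\bb\), and (a) fails.

Take \((x,\bb)\) general. If \(\theta_\g(\xi)\in F^0\g+\bb\), then \(\xi\) has a lift in \(\ker df\), and (\ref{kernel}) gives \(\theta_\g(\xi)=0\). In other words,
\[\theta_\g(T_xX)\longrightarrow\frac{F^{-1}\g+\bb}{F^0\g+\bb}\]
is injective. Its target has dimension \(r(\g)\). The inequality \(r(\g)\leq h^\vee-2\) is part of Proposition~\ref{subsystem}.

2) Take \(Y=X\), let \(Z\) be the flag variety containing \(F^0\g_x\), and let \(f\) be the period map of \(\g\). Since \(\g^{-2}\neq0\), (a) fails. By (b), at a general point \(\ker\theta_\g\) is the image of the tangent space of a variety \(L\) on which \(\g\) has trivial monodromy. The simple factors \(\g_i\) are Galois conjugates of \(\g\), and the monodromy matrices are rational. So every \(\g_i\) has trivial monodromy on \(L\). By (B) and Proposition~\ref{structure}, \(\ker\theta_\g=\ker\theta\).

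3) Here \(\g\) is the only simple factor, so \(\theta=\theta_\g\). Let \(Z\) be the projective space of lines in a fiber of \(V\). Let \(Y\) be the bundle of lines in \(F^{p+1}\), with its tautological section. At \((x,\C v)\) the image of \(df\) lies in \(F^p_x/\C v\). If (a) held, we would have \(\g F^{p+1}_x\subset F^p_x\), contrary to Proposition~\ref{jump}.

A vector \(\xi\in T_xX\) has a lift in \(\ker df\) exactly when \(\theta(\xi)\) annihilates the class of \(v\) in \(\Gr_F^{p+1}\). For general \((x,v)\), (\ref{kernel}) shows that this forces \(\theta(\xi)=0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}(1)]
If \(w=2\) and \(h^{2,0}=1\), then \(\dim D=m\). In all other cases the orthogonal or symplectic algebra of \(Q\) is simple and not Hermitian, and it acts irreducibly. Apply Theorem~\ref{generalthm}(3) with \(p=1,\ldots,w-1\).
\end{proof}

For the cohomology of surfaces and threefolds we obtain a bound which needs no hypothesis on the monodromy.

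\begin{cor}
Let \(V\) be a global real variation of weight \(w=2\) or \(3\), with \(H^p=0\) unless \(0\leq p\leq w\). The sum of \(d(\g_i)\) over the non-Hermitian factors is at most \(h^{w-1,1}\).
\end{cor}

\begin{proof}
A fiber of \(V\) is a sum of graded irreducible \(\m\)-modules, each a tensor product of \(\g_i\)-modules. In a nontrivial module of a non-Hermitian factor, the extreme degrees differ by at least two. As \(w\leq3\), no summand involves two such factors. So the sum of the spaces \(V_i=\g_iV\), over the non-Hermitian \(\g_i\), is direct.

We have \(\g_i^{-2}H^w\neq0\). For \(w=3\) this holds because the components \(H^3\to H^1\) and \(H^2\to H^0\) of an element of \(\g_i^{-2}\) are adjoint up to sign. Choose \(v\in H^w\) and a linear form \(u\) on \(H^{w-2}\) such that \(\varphi(A)=u(Av)\) is nonzero on \(\g_i^{-2}\). Then
\[\omega_\varphi(\xi,\eta)=u(\xi\eta v)-u(\eta\xi v)\]
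has rank at most \(2\dim(V_i\cap H^{w-1})\). Hence \(d(\g_i)\leq r(\g_i)\leq\dim(V_i\cap H^{w-1})\), and we sum over \(i\).
\end{proof}

\section{Hermitian Subdomains and the Flexible Case}

Let \(D\) be a period domain and \(F\in D\). Consider a connected subgroup of the real isometry group of \(Q\) whose complexified Lie algebra is reductive and has the form \(\mathfrak l^{-1}\oplus\mathfrak l^0\oplus\mathfrak l^1\) for the grading defined by \(F\). The orbit of \(F\) is a Hermitian symmetric domain of dimension \(\dim\mathfrak l^{-1}\), and it is horizontal. These orbits are the subdomains meant in Theorem~\ref{hermthm}.

\begin{proof}[Proof of Theorem~\ref{hermthm}]
1) Given such a subdomain, the derived group of its defining group contains a torsion free cocompact lattice \cite{Bo}. The quotient of the subdomain by this lattice is projective, and it carries a variation of the same dimension.

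Conversely, let \(V\) be a global real variation and fix \(x\in X\). The algebra \(\mathfrak s=[\m_x,\m_x]\) is defined over \(\R\). The real points of \(\mathfrak s^0\) preserve the Hodge metric, so they form a compact Lie algebra. Let \(\mathfrak t\) be the complexification of a maximal abelian subalgebra of it. Then \(\mathfrak t\) is a Cartan subalgebra of \(\mathfrak s\), and complex conjugation exchanges the root spaces of \(\alpha\) and \(-\alpha\).

If \(\g_i\) is Hermitian, let \(\Psi_i\) be its whole root system. Otherwise let \(\Psi_i\) be given by Proposition~\ref{subsystem}. The sum \(\mathfrak l\) of \(\mathfrak t\) and the root spaces of all the \(\Psi_i\) is reductive, is defined over \(\R\), and has only the degrees \(0,\pm1\). By Theorem~\ref{generalthm}(1) and Proposition~\ref{structure},
\[\dim\mathfrak l^{-1}\geq\sum d(\g_i)\geq d(V).\]

2) Write \(h^{2,0}=p\) and \(h^{1,1}=2s+1\), with \(p\geq3\) and \(s\geq1\). The subgroup \(U(p,s)\) gives a subdomain of dimension \(ps\). The maximum for germs is \(ps+1\) by \cite{C}, \cite{M}. Suppose that a global variation has dimension \(ps+1\). At a general point regard \(\mathfrak a=\theta(T_xX)\) as a subspace of \(\Hom(H^2,H^1)\). It is abelian, which means that
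\begin{equation}\label{abelian}
Q(\xi u,\eta u')=Q(\eta u,\xi u')\qquad(\xi,\eta\in\mathfrak a,\ u,u'\in H^2).
\end{equation}

Choose \(v\in H^2\) such that \(S=\mathfrak av\) has maximal dimension, and let \(\mathfrak a_v\subset\mathfrak a\) be the annihilator of \(v\). By maximality \(\mathfrak a_vH^2\subset S\), and by (\ref{abelian}) \(\mathfrak a_vH^2\subset S^\perp\). So \(\mathfrak a_v\subset\Hom(H^2/\C v,W)\), where \(W=S\cap S^\perp\) is isotropic. It follows that
\[ps+1=\dim\mathfrak a\leq(2s+1-\dim W)+(p-1)\dim W\leq ps+1.\]
Hence \(\dim W=s\) and \(\mathfrak a_v=\Hom(H^2/\C v,W)\).

Given \(u\in H^2\), take \(u'\) outside the span of \(u\) and \(v\). We can choose \(\xi\in\mathfrak a_v\) with \(\xi u=0\) and with \(\xi u'\in W\) arbitrary. Then (\ref{abelian}) gives \(\mathfrak aH^2\subset W^\perp=W\oplus\C e\), where \(e\) is a real vector spanning the orthogonal complement of \(W\oplus\overline W\) in \(H^1\). By (\ref{abelian}) again, the \(e\)-components of the elements of \(\mathfrak a\) are proportional. Counting dimensions, we find
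\[\mathfrak a=\Hom(H^2,W)\oplus\C(\lambda\otimes e),\qquad 0\neq\lambda\in(H^2)^*.\]

Put \(N=H^2\oplus W\), so that \(V_x=N\oplus\C e\oplus\overline N\). The monodromy algebra \(\m\) contains \(\mathfrak a\) and its conjugate. Now \(\Hom(H^2,W)\) and its conjugate generate \(\mathfrak{sl}(N)\). Under \(\mathfrak{sl}(N)\), the element \(\lambda\otimes e\) and its conjugate generate \(\overline N\wedge e\) and \(N\wedge e\), and these two spaces generate \(\mathfrak{so}(V_x)\). So the monodromy is Zariski dense. Theorem~\ref{mainthm}(1) gives \(ps+1\leq2s+1\), a contradiction.
\end{proof}

\begin{rem}
In weight \(2k\) with \(h^k\) odd, Mayer \cite[\S5]{M} constructs an infinite dimensional family of germs. On each of them \(F^{k+2}\) is flat, and \(F^{k-1}/F^{k+2}\) is, up to a twist, a weight two variation of dimension \(\frac12h^{k+1}(h^k-1)+1\). If such a germ were part of a global variation, this subquotient would be global too. So when \(h^k\geq3\) and \(h^{k+1}\geq3\), no member of the family is of geometric origin.
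\end{rem}

\section{Geometric Variations of Maximal Dimension}

We now prove Theorem~\ref{mainthm}(2). The variations will be cohomology groups of \(\PP^1\) with coefficients in a variation whose Hodge numbers are all one. Each moving branch point contributes one parameter, and it adds one to each of \(h^1,\ldots,h^{w-1}\).

To identify the monodromy we use the following criterion \cite[Theorems 1.2 and 1.4]{K1}.

\begin{thm}\label{recognition}
Let \(\m\subset\End(\C^n)\) be a semisimple Lie algebra which acts irreducibly. Suppose that it contains a conjugate of \(\operatorname{diag}(1,0,\ldots,0,-1)\), or that it is normalized by an invertible \(T\) with \(\rk(T-1)=1\). Then \(\m\) is \(\mathfrak{sl}_n\), \(\mathfrak{so}_n\) or \(\mathfrak{sp}_n\).
\end{thm}

\subsection{Cohomology of the Projective Line}

Let \(U\) be an irreducible complex variation of rank \(w\geq2\) on \(\PP^1\setminus S\). Assume that its local monodromies \(T_x\) are quasi-unipotent, and that its Hodge numbers equal one in degrees \(0,\ldots,w-1\). Put \(H=H^1(\PP^1,j_*U)\), where \(j\) is the inclusion of \(\PP^1\setminus S\). The other cohomology groups vanish, and
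\begin{equation}\label{euler}
\dim H=\sum_{x\in S}\rk(T_x-1)-2w.
\end{equation}

We recall Zucker's description of the polarized Hodge structure on \(H\) (\cite{Z}; see also \cite[\S2]{D-S}). Let \(\mathcal U\) be the Deligne extension of \(U\) whose residues have eigenvalues in \([0,1)\). Let \(\mathcal U'\subset\mathcal U\otimes\Omega^1(\log S)\) consist of the forms whose residues lie in the image of \(\operatorname{Res}\nabla\). The filtered complex \(\mathcal U\to\mathcal U'\) computes \(H\) with its Hodge filtration, and its spectral sequence degenerates. The graded pieces of this complex are the maps
\[\theta_p:E^p\longrightarrow\widetilde E^{p-1},\qquad E^p=\Gr_F^p\mathcal U,\quad\widetilde E^p=\Gr_F^p\mathcal U'.\]
For \(0<p<w\) the map \(\theta_p\) is nonzero, because \(U\) is irreducible. Let \(\mathcal Q_p\) be the cokernel of \(\theta_p\). It is a torsion sheaf for \(0<p<w\), while \(\mathcal Q_w=\widetilde E^{w-1}\) is a line bundle. We have
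\begin{equation}\label{graded}
\Gr_F^pH=H^0(\mathcal Q_p)\quad(0<p\leq w),\qquad\dim\Gr_F^0H=-\deg E^0-1.
\end{equation}

Fix \(x\in\PP^1\), and enlarge \(S\) so that it contains \(x\). The filtration of the fiber \(\mathcal U_x\) by eigenvalues of the residue attaches one eigenvalue \(a_p\in[0,1)\) to each \(E^p\), its parabolic weight. Let \(n_p\) be the order of vanishing at \(x\) of \(E^p\to E^{p-1}\otimes\Omega^1(\log S)\).

\begin{defi}
The {\it exponents} of \(U\) at \(x\) are the numbers \(b_0,\ldots,b_{w-1}\), determined up to a common integer shift by
\[b_p\equiv-a_p\pmod\Z,\qquad b_p-b_{p-1}=n_p+a_{p-1}-a_p.\]
\end{defi}

The eigenvalues of \(T_x\) are the numbers \(e^{2\pi ib_p}\). Let \(z\) be a coordinate at \(x\), let \(e_p\) generate \(E^p\), and put \(\hat e_p=z^{-a_p}e_p\). The \(\hat e_p\) generate the Hodge bundles on any ramified cover where the monodromy is unipotent. Up to a unit,
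\[\theta\hat e_p=z^{b_p-b_{p-1}}\,\hat e_{p-1}\,dz/z.\]
This shows that \(b_0\leq\cdots\leq b_{w-1}\), and that pullback by \(z\mapsto z^N\) multiplies the exponents by \(N\). A twist by a rank one system of finite order with local monodromy \(e^{2\pi i\gamma}\) adds \(\gamma\) to the exponents. Such a twist does not change the parabolic degree \(\deg E^p+\sum_xa_p(x)\).

\begin{prop}\label{length}
For \(0<p<w\), the length of \(\mathcal Q_p\) at \(x\) is the number of integers in the open interval \((b_{p-1},b_p)\).
\end{prop}

\begin{proof}
We have \(n_p=\lceil b_p\rceil-\lceil b_{p-1}\rceil\), which is the number of integers in \([b_{p-1},b_p)\). The nilpotent part of the residue is strict for the limit Hodge filtration \cite{S}. Hence \(\widetilde E^{p-1}=E^{p-1}\otimes\Omega^1(\log S)\) at \(x\), unless \(a_{p-1}=0\) and the nilpotent part does not map \(E^p_x\) onto \(E^{p-1}_x\). In that case \(\widetilde E^{p-1}\) has colength one. This exception occurs exactly when \(b_{p-1}\in\Z\) and \(b_p>b_{p-1}\).
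\end{proof}

Now let \(U\) be a variation of this type on the complement of a union \(S\) of disjoint sections of \(\PP^1\times X\to X\). The groups \(H\) form a variation on \(X\) (\cite{Z}, \cite{Sa}). It is real of weight \(w\) if \(U\) is real. It is of geometric origin if \(U\) is, by the decomposition theorem.

\begin{prop}\label{higgs}
Let \(\xi\) be a vector field on \(X\). The map \(\theta_H(\xi):H^0(\mathcal Q_w)\to H^0(\mathcal Q_{w-1})\) is induced near each point of \(\PP^1\) by \(\theta_U(\tilde\xi)\), where \(\tilde\xi\) is any local lift of \(\xi\) tangent to \(S\).
\end{prop}

\begin{proof}
On the \v Cech complex of \(\mathcal U\to\mathcal U'\), the Gauss--Manin connection is a sum of two operators \cite{Ka-O}. The first is the Lie derivative along the local lifts, which induces \(\theta_U(\tilde\xi)\) on the graded pieces. The second is contraction with the differences of the lifts. It raises the \v Cech degree, so it does not affect the class in \(H^0(\mathcal Q_{w-1})\).
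\end{proof}

\subsection{Quadratic Twists of Hypergeometric Variations}

Let \(\alpha_0\leq\cdots\leq\alpha_{w-1}\) be rational numbers in \((-\frac12,\frac12)\) with \(\alpha_p=-\alpha_{w-1-p}\). By Levelt's theorem \cite[\S3]{B-H}, there is an irreducible rigid local system \(V_\alpha\) of rank \(w\) on \(\PP^1\setminus\{0,1,\infty\}\) with the following local monodromies:
\begin{itemize}
\item \(T_0\) has the eigenvalues \(e^{2\pi i\alpha_p}\);
\item \(\rk(T_1-1)=1\);
\item \(T_\infty\) is a single Jordan block with eigenvalue \(-1\).
\end{itemize}
Its monodromy is generated by two companion matrices. So it is defined over \(\R\), and over \(\Z\) if all \(\alpha_p=0\).

By \cite[Theorem 8.4.1]{K2}, \(V_\alpha\) is of geometric origin. It therefore underlies a complex variation. This variation is unique up to a shift \cite[1.13]{D2}, and hence it is real. Apply Schmid's theorem on the limit mixed Hodge structure to the Jordan block at \(\infty\). It shows that the Hodge numbers equal one in \(w\) consecutive degrees, which we take to be \(0,\ldots,w-1\), and that all exponents at \(\infty\) equal \(\frac12\).

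The remaining Hodge data can be read from \cite{F}. We derive them in the form we need.

\begin{prop}\label{hyper}
The exponents of \(V_\alpha\) at \(0\) are \(\alpha_0,\ldots,\alpha_{w-1}\). For \(0<p<w\), the sheaf \(\mathcal Q_p\) of \(V_\alpha\) vanishes on \(\C^*\).
\end{prop}

\begin{proof}
Let \(b_p\) be the exponents at \(0\). None of them lies in \(\frac12+\Z\). Twist \(V_\alpha\) by \(z^\gamma\), where \(\gamma\neq\frac12\) is a rational number close to \(\frac12\). By (\ref{euler}) the cohomology \(H_\gamma\) of the twist has dimension one.

As \(\gamma\) crosses \(\frac12\), the weight \(a_0\) at \(\infty\) jumps by one, while the weight \(a_0\) at \(0\) varies continuously. So \(\deg E^0\) jumps by one. By (\ref{graded}), \(\Gr_F^0H_\gamma\neq0\) for \(\gamma\) on one side of \(\frac12\). For these \(\gamma\), the sheaves \(\mathcal Q_p\) of the twist vanish for \(0<p<w\). On \(\C^*\) they are locally the same as those of \(V_\alpha\), which gives the second statement.

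At \(0\), Proposition~\ref{length} shows that no interval \((b_{p-1},b_p)\) meets \(-\gamma+\Z\). So all the \(b_p\) lie in one component of \(\R\setminus(\frac12+\Z)\). After a shift they lie in \((-\frac12,\frac12)\), and since they are nondecreasing they equal the \(\alpha_p\).
\end{proof}

The following theorem contains Theorem~\ref{mainthm}(2a). The use of quadratic twists to obtain large monodromy goes back to Katz \cite{K3}.

\begin{thm}\label{twists}
Let \(D\) and \(m\) be as in Theorem~\ref{mainthm}, and let \(1\leq n\leq\min\{m,2h^w\}\). There is a global variation of geometric origin with classifying space \(D\), Zariski dense monodromy and dimension \(n\). It is defined over \(\Z\) if \(h^1=\cdots=h^{w-1}=n\).
\end{thm}

\begin{proof}
1) {\it The construction.} For \(0<p<w\) put \(c_p=h^p-n\), and let \(c=\sum c_p\). Choose \(\epsilon\in\{0,1\}\) with \(c+\epsilon\) odd, and put
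\[N=2h^w-n+c+1,\qquad N\alpha_p=c_1+\cdots+c_p-\frac c2\quad(0\leq p\leq w-1).\]
Since \(N>c\) and \(c_p=c_{w-p}\), the numbers \(\alpha_p\) satisfy the conditions above.

Let \(X\) be the variety of \(n\)-tuples \(t=(t_1,\ldots,t_n)\) of distinct points of \(\C^*\) with \(t_i^N\neq1\). Let \(\chi_t\) be the quadratic character of the double cover \(y^2=z^\epsilon\prod(z-t_i)\). Writing \([N]\) for the map \(z\mapsto z^N\), define
\[U_t=[N]^*V_\alpha\otimes\chi_t,\qquad H_t=H^1(\PP^1,j_*U_t).\]
The system \([N]^*V_\alpha\) is semisimple and has a single Jordan block at \(\infty\), so it is irreducible. Thus \(H\) is a real variation of weight \(w\) and of geometric origin. It is defined over \(\Z\) if \(c=0\).

2) {\it The Hodge numbers.} At \(0\), the exponents of \(U_t\) are \(N\alpha_p+\frac\epsilon2\). They lie in \(\frac12+\Z\) and have successive differences \(c_p\). At \(\infty\) the exponents are equal to each other, and they are integers because \(N+n+\epsilon\) is even. At \(t_i\) they are \(p+\frac12\), by Proposition~\ref{hyper}. By the same proposition the torsion sheaves \(\mathcal Q_p\) vanish at all other points. Proposition~\ref{length} now gives
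\[\dim\Gr_F^pH=c_p+n=h^p\qquad(0<p<w).\]

The rank of \(T_x-1\) is \(w\) at \(0\) and at each \(t_i\). It is \(w-1\) at \(\infty\), and \(1\) at each \(N\)-th root of unity. By (\ref{euler}),
\[\dim H=N+nw-1=2h^w+\sum_{0<p<w}h^p.\]
By Hodge symmetry, both extreme Hodge numbers of \(H\) equal \(h^w\).

3) {\it The dimension.} Let \(\partial_i=\partial/\partial t_i\). In Proposition~\ref{higgs} use the lift \(\partial_i\) away from \(z=t_i\), and the lift \(\partial_i+\partial_z\) near \(z=t_i\). The form \(\theta_U\) is pulled back from the \(z\)-line. So it vanishes on the first lift, and on the second it gives an isomorphism \(E^{w-1}\to E^{w-2}\).

The line bundle \(\mathcal Q_w\) on \(\PP^1\) has a nonzero section, so it is globally generated. Therefore \(\theta_H(\partial_i)\) maps \(\Gr_F^wH\) onto the line \((\mathcal Q_{w-1})_{t_i}\). These \(n\) lines are independent, so \(d(H)=n\).

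4) {\it The monodromy.} Fix \(t_2,\ldots,t_n\). As a local system in \(t_1\), \(H\) is the middle convolution, with the character \(-1\), of the twist of \([N]^*V_\alpha\) by \(\bigl(z^\epsilon\prod_{i>1}(z-t_i)\bigr)^{1/2}\). Middle convolution takes an irreducible system of rank at least two to an irreducible system, and it preserves \(\rk(T_x-1)\) at finite points \(x\) (\cite[Chapters 2 and 3]{K2}, \cite[\S1]{D-S}). So \(H\) is irreducible, and its monodromy \(T\) around \(t_1=1\) satisfies \(\rk(T-1)=1\).

It remains to show that the Lie algebra \(\m\) acts irreducibly. Its commutant \(\mathcal A\subset\End H\) is a local system of semisimple algebras with finite monodromy. By (B), it has a flat Hodge grading. The derivation which defines this grading is \(\operatorname{ad}a\) for a unique \(a\in[\mathcal A,\mathcal A]\). This \(a\) is a global flat endomorphism of \(H\), so it is a scalar. Hence \(\mathcal A\) has degree zero.

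Since \(\theta_H(\partial_1)\in\m\), the algebra \(\mathcal A\) preserves the line \(\theta_H(\partial_1)\Gr_F^wH\) and acts on it by a character. A fiber of \(\mathcal A\) has finitely many characters, so this character is flat. It is globally defined on \(X\), because the line is. Its eigenspace in \(H\) is then a nonzero local subsystem, and so it is all of \(H\). Thus \(\mathcal A=\C\).

The algebra \(\m\) is irreducible and preserves \(Q\), so it is semisimple. It is normalized by \(T\). By Theorem~\ref{recognition} it is the full Lie algebra of \(\operatorname{Aut}(Q)\).
\end{proof}

\subsection{Elliptic Surfaces}

In weight two, elliptic surfaces cover a larger range. For the general Jacobian elliptic surface, the rank one operators which appear below were found by Shepherd-Barron \cite{SB}.

\begin{proof}[Proof of Theorem~\ref{mainthm}(2b)]
Write \(h^{2,0}=p\), \(h^{1,1}=q\) and \(k=p+1\). By Theorem~\ref{twists} we may assume that \(2p<q\leq10k-2\).

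1) {\it The construction.} Take a connected trivalent planar graph with \(4k\) vertices. It has \(6k\) edges and \(2k+2\) faces. It defines a cover \(\PP^1\to\PP^1\) of degree \(12k\), branched only over \(0\), \(1\) and \(\infty\). All points over \(0\) are triple, all points over \(1\) are double, and there are \(2k+2\) points over \(\infty\).

Multiplication by a transposition of two elements of one cycle splits that cycle. Since \(2k+2+q\leq12k\), we can write the monodromy at \(\infty\) as a product of \(q\) transpositions and a permutation with \(2k+2+q\) cycles. By the Riemann existence theorem we obtain a cover \(J\), still of genus zero, with the same ramification over \(0\) and \(1\). It has \(2k+2+q\) poles and \(q\) further simple ramification points \(r_1,\ldots,r_q\).

The critical values \(t_i=J(r_i)\) can be moved freely. Over a connected variety \(X\) which is \'etale over the space of the \(t_i\), we get a family
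\[J=\frac{A^3}{A^3-B^2},\]
where \(A\) and \(B\) are coprime binary forms of degrees \(4k\) and \(6k\).

Let \(U\) be the first cohomology of the fibers of the elliptic surface \(y^2=x^3-3Ax+2B\). The singular fibers are semistable and lie over the poles of \(J\), and \(E^1=\mathcal O(k)\). The variation \(H=H^1(\PP^1,j_*U)\) is integral and of geometric origin. It has rank \(2p+q\) by (\ref{euler}), and \(\mathcal Q_2=\mathcal O(k-2)\). So its Hodge numbers are \((p,q,p)\).

2) {\it The dimension.} The Kodaira--Spencer map of \(U\) vanishes at each \(r_i\). Since \(\mathcal Q_1\) has length \(q\), it has length one at these points and vanishes elsewhere. Near \(r_l\) choose a coordinate \(u\) with \(J=t_l+u^2\), and lift \(\partial/\partial t_i\) so that it annihilates \(u\). Up to a twist, \(U\) is locally the pullback under \(J\) of a variation with immersive period map. So \(\theta_U\) is nonzero on this lift exactly when \(l=i\).

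By Proposition~\ref{higgs}, the operator \(\tau_i=\theta_H(\partial/\partial t_i)\) therefore has the form
\[\tau_i(v)=Q(v,x_i)e_i-Q(v,e_i)x_i.\]
Here \(e_1,\ldots,e_q\) is a basis of \(H^{1,1}\), and \(x_i\in H^{0,2}=H^0(\mathcal O(p-1))^*\) is evaluation at \(r_i\). Thus \(d(H)=q\).

3) {\it The monodromy.} If \(p=1\), the \(\tau_i\) span \(\mathfrak{so}(Q)^{-1}\). Together with their conjugates they generate \(\mathfrak{so}(Q)\), and we are done.

Let \(p\geq2\). Any \(p\) of the \(x_i\) are independent, and
\[\tau_i\tau_l(v)=-Q(e_i,e_l)Q(v,x_l)x_i.\]
The \(\tau_i\) commute, so the basis \(e_i\) is orthogonal. In particular \(Q(e_i,e_i)\neq0\), and \(\tau_i^2\) has image \(\C x_i\).

Let \(a\) be an idempotent of degree zero in the commutant of \(\m\). It preserves every line \(\C x_i\). Since \(q>p\), it is a scalar on \(H^{0,2}\), and after replacing \(a\) by \(1-a\) we may assume that this scalar is zero. The \(\tau_i\) have no common kernel on \(H^{1,1}\) or on \(H^{2,0}\). So \(a\) vanishes first on \(H^{1,1}\) and then on \(H^{2,0}\).

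The commutant is a graded semisimple algebra, and we have shown that it has no nontrivial idempotent of degree zero. Its grading is inner, so it must be \(\C\). Thus \(\m\) is irreducible and semisimple. It contains \(\tau_1\), which has Jordan type \((3,1,\ldots,1)\). By the Jacobson--Morozov theorem it contains a conjugate of \(\operatorname{diag}(1,0,\ldots,0,-1)\). Theorem~\ref{recognition} gives \(\m=\mathfrak{so}(Q)\).
\end{proof}

\begin{rem}
For every \(D\) as in Theorem~\ref{mainthm}, the maximal dimension of a global variation with Zariski dense monodromy lies between \(\min\{m,2h^{w,0}\}\) and \(m\). We have not determined it in general outside the range of Theorem~\ref{mainthm}(2). The upper bound is attained in further cases, for example by quintic threefolds, whose Hodge numbers are \((1,101,101,1)\). We also do not know whether the examples of Theorem~\ref{twists} can always be replaced by variations defined over \(\Z\).
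\end{rem}

\begin{rem}
Kr\"amer, Litt and Maculan \cite{K-L-M} construct variations with monodromy \(E_6\) from the Fano surfaces of cubic threefolds. Their Hodge numbers are \((6,15,6)\), which corresponds to the grading of Example~\ref{contactex}. The contact rank is \(10\), exactly the number of moduli of a cubic threefold. It would be interesting to know whether the bounds \(16\) and \(28\) for \(E_7\) and \(E_8\) are attained.
\end{rem}

\end{document}
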